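\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Fr\"oberg's conjecture and Ulrich complexity]{The fine grading,
Fr\"oberg's conjecture, and Ulrich bundles of bounded rank}
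\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13D40, 14J60; Secondary: 13C14.}

\begin{abstract}
We study the rank of a general matrix of forms by passing from the total
degree to the fine grading. We show that general forms of degrees at least
$d$ in $n$ variables have the Hilbert function conjectured by Fr\"oberg up
to degree $2d-n+1$. This proves the conjecture for $\binom{2n-2}{n-1}$ or
more forms of any one degree. We also show that for every smooth projective
variety $X$ and ample line bundle $H$, the Ulrich complexity of $(X,H^m)$
is bounded as $m$ tends to infinity.
\end{abstract}
\maketitle

\section*{Introduction}

In 1985 R.~Fr\"oberg \cite{Fr} conjectured that the quotient of
$S=\kk[x_1,\ldots,x_n]$ by general forms of degrees $d_1,\ldots,d_r$ has
Hilbert series
\[ \Big[\prod_{s=1}^r(1-z^{d_s})\Big/(1-z)^n\Big]_+, \]
where the bracket cuts the series off at its first non-positive
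coefficient. This holds for $r\le n$, for $n=2$ by \cite{Fr}, for $n=3$ by
D.~Anick \cite{An}, and for $r=n+1$ in characteristic $0$ by R.~Stanley
\cite{St}. For forms of one degree $d$, M.~Hochster and D.~Laksov \cite{HL}
proved it in degree $d+1$, and M.~Aubry \cite{Au} in degree $d+\delta$ when
$d$ is sufficiently large compared with $\delta$. M.~Boij, E.~Dannetun and
S.~Lundqvist \cite{BDL} treat degree $d+2$ for $d>2$, and all degrees below
$2d$ when $n$ is large compared with $d$. G.~Nenashev \cite{Ne} obtains the
whole series for $r$ in certain intervals which move with $d$. We know of
no pair $n\ge4$, $r\ge n+2$ for which the conjecture has been proved for
infinitely many $d$. The following example shows the idea of our approach.

\begin{example}
Take nine general forms of degree $14$ in four variables. Since
$9\dim S_{11}=3276=\dim S_{25}$, they ought to generate $S_{25}$. A
functional on $S_{25}$ which gives a pairing of rank $w$ between $S_{11}$
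and $S_{14}$ imposes $9w$ conditions on the forms if it is to vanish on
their ideal. So it is enough that such functionals depend on at most $9w$
parameters. The total degrees give no reason for this, but the
$\ZZ^4$-grading does. The character of $S_j$ is the Schur polynomial $s_j$,
and
\[ s_{25}=e_1\cdot s_{12}^{(2)}+e_3\cdot s_{11}^{(2)}, \]
where the $e_i$ are elementary symmetric polynomials and $(2)$ denotes the
substitution $t_i\mapsto t_i^2$. It will follow that if $U\subseteq S_{11}$
fills a given proportion of $S_{11}$, then $S_3U^2$ fills at least that
proportion of $S_{25}$. This bounds the tangent space to our family of
functionals by exactly $9w$.
\end{example}

\begin{theoremA}
Fr\"oberg's conjecture holds in all degrees up to $2d-n+1$, where $d$ is
the least degree of the forms. It holds in full if at least
$\binom{2n-2}{n-1}$ of the forms have degree $d$, or if more than $2^{n-1}$
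of them do and $d$ is large.
\end{theoremA}

So for forms of equal degree in a given number of variables, only finitely
many values of $r$ are left. We do not prove the whole conjecture: the
argument stops before degree $2d$, where the Koszul relations begin.

Our second problem is also one of maximal rank. D.~Eisenbud and
F.-O.~Schreyer \cite{ES03} asked whether every embedded projective variety
carries an Ulrich sheaf, and what its least rank is. This rank is the
\emph{Ulrich complexity} of \cite{BES}. C.~Anghel \cite{Ang} and
A.~F.~Lopez \cite{Lo} recently found smooth varieties with no Ulrich sheaf
for a given embedding. On the other hand, I.~Coskun and J.~Huizenga
\cite{CH} showed that a smooth complex surface has an Ulrich bundle of rank
two for every high power of an ample line bundle. In higher dimension
O.~Genc and Lopez \cite{GL} record that even existence for sufficiently
ample polarizations is open. We extend the theorem of \cite{CH}, including
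the boundedness of the rank, to all dimensions and characteristics.

\begin{theoremB}
Let $X$ be a smooth projective variety and $H$ an ample line bundle. There
is an integer $R$ such that $(X,H^m)$ carries an Ulrich bundle of rank $R$
for every sufficiently large $m$.
\end{theoremB}

The approach has parallels in G.~Fl{\o}ystad's study \cite{Fl} of multigraded
Betti diagrams. There a condition on total degrees is analysed in the
$\ZZ^n$-grading. The data become Laurent polynomials, which are compared
through their lexicographic leading terms. The linear conditions on them
are solved by maximal minors, and the substitution $t_i\mapsto t_i^r$ is
handled by splitting according to the characters of $(\ZZ/r)^n$. We work
with subspaces, replacing a dimension by the diagram of leading
exponents.

Other ingredients also have precedents. Counting parameters on an incidence
variety is the method of \cite{HL}, and the tangent spaces to catalecticant
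loci are in \cite{IK}. Line bundles on $(\PP^1)^n$ were used to construct
supernatural bundles in \cite{ES09}, and lim Ulrich sequences in
\cite{IMW}. That a space of matrices which shrinks no subspace contains an
invertible matrix after taking multiples is known, see \cite{DM}. But the
multiple needed there grows with the size of the matrices, and for
Theorem~B we must keep it bounded.

Section 1 states the results precisely and collects the parameter counts.
Section 2 proves Theorem A. In Section 3 we prove a maximal rank theorem
for the cohomology of bundles on $(\PP^1)^n$, and in Section 4 we deduce
Theorem B from it.

\section{Two problems of maximal rank}

The field $\kk$ is algebraically closed, of any characteristic. Varieties
are reduced and irreducible.

\subsection{General forms}
Let $n\ge2$ and $N_j=\dim S_j$, so that $N_j=0$ for $j<0$.

\begin{theorem}\label{ThmFr}
Let $f_1,\ldots,f_r$ be general forms of degrees $d_1,\ldots,d_r\ge d\ge1$.
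For $b\le 2d-n+1$,
\[ \dim\big(S/(f_1,\ldots,f_r)\big)_b
   =\max\Big\{0,\ N_b-\sum_{s=1}^rN_{b-d_s}\Big\}. \]
\end{theorem}

The proof is in Section \ref{SecForms}. For $b<2d$ the number
$N_b-\sum N_{b-d_s}$ is the coefficient of $z^b$ in Fr\"oberg's series
before truncation. A quotient of $S$ which vanishes in one degree vanishes
in all higher ones. So the theorem is the conjecture in the stated range.

\begin{corollary}\label{CorFr}
Let $d$ be the least degree of the forms and suppose $r_0$ of them have
degree $d$. Fr\"oberg's conjecture holds in all degrees if
\[ d\ge n-1\quad\text{and}\quad r_0\ge\binom{2d}{n-1}\Big/\binom{d}{n-1}. \]
In particular it holds if $r_0\ge\binom{2n-2}{n-1}$, or if $r_0>2^{n-1}$
and $d$ is large.
\end{corollary}

\begin{proof}
The inequality says that $r_0N_{b-d}\ge N_b$ for $b=2d-n+1$. So the
quotient vanishes in this degree, and Theorem \ref{ThmFr} determines the
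whole series. The bound equals $\prod_{i=0}^{n-2}(2d-i)/(d-i)$. It is
non-increasing in $d$, equals $\binom{2n-2}{n-1}$ for $d=n-1$, and tends to
$2^{n-1}$. If $d<n-1$ and $r_0\ge\binom{2n-2}{n-1}$, the forms span $S_d$
and the conjecture is clear.
\end{proof}

In four variables this covers $r\ge20$ forms of any one degree, and $r\ge9$
forms of degree $d\ge14$.

\subsection{Ulrich bundles}
Let $X$ be a projective variety of dimension $n\ge1$ and $L$ a very ample
line bundle. A nonzero coherent sheaf $E$ is \emph{Ulrich} if
$E\otimes L^{-j}$ has no cohomology for $j=1,\ldots,n$. By
\cite[Proposition 2.1]{ES03} the direct image of such a sheaf under a finite
linear projection to $\PP^n$ is a trivial bundle. Hence $E$ is maximal
Cohen--Macaulay at every point.

\begin{theorem}\label{ThmUl}
Let $X$ be a Cohen--Macaulay projective variety of dimension $n\ge1$ and
$H$ an ample line bundle. There are integers $R$ and $m_0$ such that
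$(X,H^m)$ carries an Ulrich vector bundle of rank $R$ for all $m\ge m_0$.
\end{theorem}

The proof is in Section \ref{SecUlrich}. The hypothesis is necessary, since
a variety with a maximal Cohen--Macaulay vector bundle is Cohen--Macaulay.
Our $R$ depends on $X$ and $H$, whereas for complex surfaces $R=2$ always
works.

\begin{question}
For smooth $X$, can $R$ be chosen to depend only on $n$?
\end{question}

\subsection{Counting parameters}
Vector spaces here are finite dimensional. Given a bilinear map
$\cP\times A\to E$ and subspaces $\cK\subseteq\cP$ and $U\subseteq A$, we
write $\cK U$ for the span of the products.

\begin{lemma}\label{LemTangent}
Let $Z$ be the set of $v\in A$ with $\dim\cP v=w$. For $v\in Z$ let $\cK$ be
the kernel of $\psi\mapsto\psi v$. The dimension of $Z$ at $v$ is at most
that of $\{v'\in A:\cK v'\subseteq\cP v\}$.
\end{lemma}

\begin{proof}
The set $Z$ is the inverse image, under a linear map $A\to\Hom(\cP,E)$, of
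the variety of maps of rank $w$. The tangent space to this variety at a
point consists of the maps which carry its kernel into its image.
\end{proof}

\begin{lemma}\label{LemCount}
Let $\cP_s\times A_s\to E$ be bilinear maps for $s=1,\ldots,N$. Suppose that
$p_s,q\ge0$ satisfy
\[ \dim U\le p_s\dim\cK U+q\codim\cK \]
for all subspaces $U\subseteq A_s$ and $\cK\subseteq\cP_s$. Then the set of
$(v_1,\ldots,v_N)$ with $\dim\sum_s\cP_sv_s=w$ has dimension at most
$(\sum_sp_s+q)w$.
\end{lemma}

\begin{proof}
Put $W_s=\sum_{i\le s}\cP_iv_i$, and divide the set into pieces on which the
numbers $w_s=\dim W_s/W_{s-1}$ are constant. Fix $v_1,\ldots,v_{s-1}$ and
apply Lemma \ref{LemTangent} with target $E/W_{s-1}$. The dimension of the
set of possible $v_s$ is bounded by that of a space $U$ with
$\cK U\subseteq W_s$, where $\codim\cK=w_s$. So it is at most $p_sw+qw_s$.
Now sum over $s$.
\end{proof}

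\begin{lemma}\label{LemIso}
Let $\cL\subseteq\Hom(A,B)$ be a subspace, with $\dim A=\dim B$. Let
$\Sigma_i\subseteq A\setminus0$ and $\Sigma'_j\subseteq B^*\setminus0$ be
finitely many constructible sets, stable under nonzero scalars. Suppose:

a. $\dim\Sigma_i\le\dim\cL v$ for all $v\in\Sigma_i$, and
$\dim\Sigma'_j\le\dim\lambda\cL$ for all $\lambda\in\Sigma'_j$.

b. If $v$ and $\lambda$ are nonzero and $\lambda(\cL v)=0$, then $v$ is in
some $\Sigma_i$ or $\lambda$ is in some $\Sigma'_j$.

\noindent Then a general element of $\cL$ is an isomorphism.
\end{lemma}

\begin{proof}
The pairs $(\phi,v)\in\cL\times\Sigma_i$ with $\phi v=0$ form a set of
dimension at most $\dim\cL$, and the nonempty fibres over $\cL$ have
positive dimension. So a general $\phi$ kills no element of any $\Sigma_i$.
In the same way $\lambda\phi\ne0$ for all $\lambda$ in all the $\Sigma'_j$.

Take such a $\phi$ whose rank is the largest occurring in $\cL$. If it is
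singular, choose nonzero $v$ and $\lambda$ with $\phi v=0$ and
$\lambda\phi=0$. By b.\ there is $\psi\in\cL$ with $\lambda(\psi v)\ne0$.
Then $\phi+\epsilon\psi$ has larger rank for general $\epsilon\in\kk$, a
contradiction.
\end{proof}

\section{Monomials and general forms}\label{SecForms}

\subsection{Proportions of monomials}
The next lemma is a standard property of P\'olya's urn.

\begin{lemma}\label{LemUrn}
For $i,j\ge0$ there is a random pair $(x^u,x^w)$ of monomials of degrees $i$
and $j$ such that each of $x^u$, $x^w$ and $x^{u+w}$ is uniformly
distributed among the monomials of its degree.
\end{lemma}

\begin{proof}
Give the pair a probability proportional to $\prod_k\binom{u_k+w_k}{u_k}$.
For fixed $u$ these numbers add up to the coefficient of $z^j$ in
$(1-z)^{-i-n}$, which does not depend on $u$. The case of fixed $w$ is
symmetric. For fixed $u+w$ they add up to $\binom{i+j}{i}$.
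\end{proof}

\begin{corollary}\label{CorMono}
For a homogeneous ideal $I$, the proportion $\dim I_j/N_j$ is a
non-decreasing function of $j\ge0$.
\end{corollary}

\begin{proof}
Passing to leading terms we may assume that $I$ is a monomial ideal. Then
$x^u\in I$ implies $x^{u+w}\in I$.
\end{proof}

\begin{proposition}\label{ProSquare}
Let $U\subseteq S_a$ be a subspace and $b\ge2a+n-1$. Then
\[ \dim(S_{b-2a}U^2)/N_b\ \ge\ \dim U/N_a. \]
\end{proposition}

\begin{proof}
Let $J$ be the ideal generated by the leading monomials of $U$. A monomial
of degree $b$ is uniquely of the form $m_0m^2$, with $m_0$ a squarefree
monomial and $m$ a monomial. Here $2\deg m\ge b-n\ge2a-1$, so $\deg m\ge a$.
If $m\in J$, then $m_0m^2$ is divisible by the square of a leading monomial
of $U$. It is therefore a leading monomial of $S_{b-2a}U^2$.

For fixed $m_0$, the factor $m$ runs through all monomials of one degree,
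and this degree is at least $a$. By Corollary \ref{CorMono}, the proportion
of them lying in $J$ is at least $\dim U/N_a$. Now sum over $m_0$.
\end{proof}

\subsection{Catalecticant loci}
For $\lambda\in S_b^*$ let $I=I(\lambda)$ be the ideal with
\[ I_j=\{g\in S_j:\lambda(gS_{b-j})=0\}, \]
and put $h_\lambda(j)=\codim I_j$. This is the rank of the pairing of $S_j$
with $S_{b-j}$, so $h_\lambda(j)=h_\lambda(b-j)$.

\begin{theorem}\label{ThmCat}
If $a\ge0$ and $b\ge2a+n-1$, the set of $\lambda\in S_b^*$ with
$h_\lambda(a)=w$ has dimension at most $wN_b/N_a$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{LemTangent} to the contraction
$S_{b-a}\times S_b^*\to S_a^*$. At $\lambda$ we have $\cK=I_{b-a}$ and
$\cP\lambda=I_a^\perp$. So the dimension at $\lambda$ is at most the
codimension of $I_aI_{b-a}$ in $S_b$. Since $I$ is an ideal, this product
contains $S_{b-2a}I_a^2$. By Proposition \ref{ProSquare} its codimension is
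at most $wN_b/N_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFr}]
The left side, call it $\kappa$, is clearly at least the right side. We may
discard the forms of degree greater than $b$, and assume $b\ge d$. Put
$a=b-d$, so that $b\ge2a+n-1$.

Let $\cL=\bigoplus_sS_{d_s}$. Consider the pairs
$(f,\lambda)\in\cL\times S_b^*$ such that $\lambda$ vanishes on
$(f_1,\ldots,f_r)_b$. They form a set of dimension at least
$\dim\cL+\kappa$. For given $\lambda$ the condition is that
$f_s\in I(\lambda)$ for all $s$. Let $h_\lambda(a)=\theta N_a$, where
$0\le\theta\le1$. Since $b-d_s\le a$, Corollary \ref{CorMono} shows that the
number of conditions on $f_s$ is
\[ h_\lambda(d_s)=h_\lambda(b-d_s)\ge\theta N_{b-d_s}. \]
By Theorem \ref{ThmCat}, the $\lambda$ with a given $\theta$ depend on at
most $\theta N_b$ parameters. Hence
$\kappa\le\theta(N_b-\sum_sN_{b-d_s})$ for some $\theta\in[0,1]$.
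\end{proof}

\section{Vector bundles on a product of lines}

We now prove a maximal rank theorem for higher cohomology, with an arbitrary
vector bundle as coefficients. Only Theorem \ref{ThmMax} and Lemma
\ref{LemVanish} are needed afterwards.

\subsection{Boxes}
Let $P=(\PP^1)^n$, with affine coordinates $t_1,\ldots,t_n$. For $a\in\ZZ^n$
and $c\in\ZZ$ we write $a+c$ for $a+(c,\ldots,c)$, and $\cO(c)$ for
$\cO(c,\ldots,c)$. Inequalities between vectors are meant in every
coordinate.

Suppose that no $a_i$ is $-1$. The cohomology $V_a$ of $\cO(a)$ lies in a
single degree, namely the number of negative $a_i$. It has a basis of
Laurent monomials $t^u$, with $u$ in the box
\[ \Pi_a=\prod_iI(a_i),\qquad
I(a_i)=\begin{cases}\{0,\ldots,a_i\}&a_i\ge0,\\
\{a_i+1,\ldots,-1\}&a_i\le-2.\end{cases} \]
Let $a\le b$ be two such vectors \emph{of the same type}, meaning that the
same coordinates are negative. The product $V_{b-a}\times V_a\to V_b$ sends
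$(t^w,t^u)$ to $t^{u+w}$ if $u+w\in\Pi_b$, and to zero otherwise.

Order $\ZZ^n$ lexicographically. For a subspace $U\subseteq V_a^D$, let
$U[u]\subseteq\kk^D$ be the space of coefficients of $t^u$ in those elements
of $U$ which involve no smaller exponent. Then $\dim U=\sum_u\dim U[u]$. If
$Y$ is a matrix over $V_{b-a}$ which involves no exponent smaller than $w$,
and $Y_w$ is its coefficient of $t^w$, then
\begin{equation}\label{EqLead}
Y_w\cdot U[u]\subseteq(YU)[u+w]\qquad\text{whenever }u+w\in\Pi_b.
\end{equation}

\begin{lemma}\label{LemRobust}
Let $a\le b$ be of the same type. For subspaces $U\subseteq V_a^D$ and
$\cK\subseteq V_{b-a}$,
\[ \frac{\dim U}{|\Pi_a|}\le\frac{\dim\cK U}{|\Pi_b|}
   +D\,\frac{\codim\cK}{|\Pi_{b-a}|}. \]
\end{lemma}

\begin{proof}
There is a random pair $(u,w)$ with $u$, $w$ and $u+w$ uniformly distributed
on $\Pi_a$, $\Pi_{b-a}$ and $\Pi_b$. To get it, use Lemma \ref{LemUrn} for
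two variables independently in each coordinate. In a negative coordinate
apply it to the decomposition $-1-u_i=(-1-u_i-w_i)+w_i$.

If $w$ is the smallest exponent of an element of $\cK$, then
$\dim U[u]\le\dim(\cK U)[u+w]$ by \eqref{EqLead}. For the remaining
$\codim\cK$ values of $w$, use $\dim U[u]\le D$. Now take expectations.
\end{proof}

\begin{lemma}\label{LemGrid}
Let $a\le b$ be of the same type and put
\[ \gamma=\frac1n\min_i\frac{b_i-a_i}{\max\{|I(a_i)|,|I(b_i)|\}}. \]
If $T\subseteq\Pi_a$ has density $\sigma$, then
$T^+=(T+\Pi_{b-a})\cap\Pi_b$ has density at least
$\sigma+\gamma\sigma(1-\sigma)$ in $\Pi_b$.
\end{lemma}

\begin{proof}
First let $n=1$. Put $\delta=b-a$ and assume $T$ is not empty. If $a\ge0$
then $|T^+|\ge|T|+\delta$, so the density is at least
$\sigma+\gamma(1-\sigma)$. Let $b\le-2$, and assume that the complement $C$
of $T^+$ is not empty. The set $C-\{0,\ldots,\delta\}$ has at least
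$|C|+\delta$ elements, lies in $\Pi_a$, and misses $T$. So $|T^+|\ge|T|$,
and the density is at least $\sigma+\gamma\sigma$.

For general $n$ we obtain $T^+$ by performing this operation in each
coordinate, in any order. No step lowers the density. Let $v_i$ be the
average of $\tau(1-\tau)$ over the lines of $\Pi_a$ in direction $i$, where
$\tau$ is the density of $T$ on the line. Starting with coordinate $i$ gains
at least $n\gamma v_i$.

It remains to see that $\sum v_i\ge\sigma(1-\sigma)$, which is the
Efron--Stein inequality. Two independent uniform points of $\Pi_a$ are
separated by $T$ with probability $2\sigma(1-\sigma)$. Pass from one to the
other by changing one coordinate at a time. The $i$-th step enters or leaves
$T$ with probability $2v_i$, and the inequality follows.
\end{proof}

\subsection{Growth of subspaces}

\begin{lemma}\label{LemVanish}
Let $F$ be a vector bundle on $P$. If all $|a_i|$ are large, then $F(a)$ has
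cohomology only in degree $\kappa$, the number of negative $a_i$.
\end{lemma}

\begin{proof}
Take the first $n+1$ steps of a left resolution of $F$ by sums of line
bundles. After twisting by $a$ these terms have cohomology only in degree
$\kappa$, so $H^j(F(a))=0$ for $j>\kappa$. For $j<\kappa$ apply this to
$F^\vee$ and use Serre duality.
\end{proof}

Let $K$ be the function field of $P$. Fix a vector bundle $F$ of rank
$\ell>0$, and a coherent sheaf $\cA$ of commutative $\cO_P$-algebras acting
on $F$. We assume:
\begin{equation}\label{EqField}
\parbox{0.8\textwidth}{The generic fibre of $\cA$ is a field, over which the
generic fibre of $F$ has dimension one.}
\end{equation}
The same then holds for $F^\vee$. Write $H_a$ for the cohomology of $F(a)$
and $h_a$ for its dimension. The space $\cH_\delta=H^0(\cA(\delta))$ maps
$H_a$ to $H_{a+\delta}$. For $\delta\ge0$ these maps include the
multiplications by elements of $V_\delta$.

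Let $\mu$ be a real parameter tending to infinity. For $\alpha\in\RR^n$ with
nonzero coordinates, $a\sim\mu\alpha$ means that $a\in\ZZ^n$ and
$a-\mu\alpha=o(\mu)$. All estimates are uniform in vectors obeying a common
bound $o(\mu)$. By Lemma \ref{LemVanish} and Riemann--Roch, such an $a$
satisfies
\begin{equation}\label{EqSize}
h_a=(\ell+o(1))\,|\Pi_{a+c}|=(\ell+o(1))\,\mu^n\prod_i|\alpha_i|
\end{equation}
for each fixed $c$.

Choose $c\ge0$ such that $F(c)$, $F^\vee(c)$ and $\cA(c)$ are globally
generated. Then $F$ is a subbundle of some $\cO(c)^D$. Lemma \ref{LemVanish},
applied to the quotient bundle, gives for large $\mu$ inclusions
\begin{equation}\label{EqEmbed}
H_a\subseteq V_{a+c}^D,
\end{equation}
which commute with multiplication by forms.

\begin{proposition}\label{ProGrow}
Let $\alpha<\beta$ lie in the same open orthant. There is $\gamma>0$ such
that for $a\sim\mu\alpha$, $b\sim\mu\beta$ and $\mu$ large, every subspace
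$U\subseteq H_a$ with $\dim U\le h_a/2$ satisfies
\[ \dim(\cH_{b-a}U)/h_b\ \ge\ (1+\gamma)\dim U/h_a. \]
\end{proposition}

\begin{proof}
Choose $\gamma_0\in(0,1)$ which for large $\mu$ is at most the constant of
Lemma \ref{LemGrid} for the pairs $(a+c,b+c)$ and $(a-c,b-2c)$. We show that
$\gamma=\gamma_0/3$ works. Put $\theta=\dim U/h_a$.

\medskip\noindent
1. Suppose $\theta\le1/(4\ell)$. Regard $U$ as a subspace of $V_{a+c}^D$ by
\eqref{EqEmbed}, and put $T_k=\{u:\dim U[u]\ge k\}$ for $k\ge1$. By
\eqref{EqSize} each $T_k$ has density at most $1/2$. By \eqref{EqLead} we
have $\dim(V_{b-a}U)[p]\ge k$ for $p\in T_k^+$. So Lemma \ref{LemGrid} gives
\[ \frac{\dim V_{b-a}U}{|\Pi_{b+c}|}\ge\sum_k\frac{|T_k^+|}{|\Pi_{b+c}|}
   \ge\Big(1+\frac{\gamma_0}2\Big)\frac{\dim U}{|\Pi_{a+c}|}. \]
The claim follows from \eqref{EqSize}.

\medskip\noindent
2. Suppose $1/(4\ell)\le\theta\le1/2$. Fix maps
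$\jmath:\cO(-c)^\ell\to F$ and $\iota:F\to\cO(c)^\ell$ which are
isomorphisms at the generic point. Let $U'\subseteq V_{a-c}^\ell$ be the
inverse image of $U$ under $\jmath$. Its codimension is at most that of $U$,
so $\dim U'\ge(\theta-o(1))\,\ell\,|\Pi_{a-c}|$.

Extend scalars from $\kk$ to $K$; this changes no dimension. The generic
point of $P$ becomes a rational point $\xi$, and we choose the coordinates
$t_i$ so that they vanish at $\xi$. In these coordinates the set
$T=\{u:U'[u]\ne0\}$ has density at least $\theta-o(1)$.

For $y\in H^0(\cA(c))$ the composite $Y=\iota y\jmath$ is an
$\ell\times\ell$ matrix over $V_{3c}$, with constant term
$Y_0=\iota(\xi)y(\xi)\jmath(\xi)$. The elements $y(\xi)$ span the generic
fibre of $\cA$ over $K$. By \eqref{EqField}, the images of any nonzero
vector of $K^\ell$ under the matrices $Y_0$ therefore span $K^\ell$.

The subspace $W=\iota(\cH_{b-a}U)$ of $V_{b+c}^\ell$ contains $t^wYU'$ for
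all $y$ and all $w\in\Pi_{b-a-c}$. Hence \eqref{EqLead} gives
$W[p]=K^\ell$ for every $p$ in $(T+\Pi_{b-a-c})\cap\Pi_{b+c}$. Apply Lemma
\ref{LemGrid} to the pair $(a-c,b-2c)$. The boxes $\Pi_{b-2c}$ and
$\Pi_{b+c}$ differ by $o(\mu^n)$ points, and
$\sigma+\gamma_0\sigma(1-\sigma)$ is increasing on $[0,1]$. So
\[ \dim(\cH_{b-a}U)/h_b\ \ge\ \dim W/h_b\ \ge\
   \theta+\gamma_0\theta(1-\theta)-o(1). \]
In our range of $\theta$ this is at least $(1+\gamma)\theta$ for large $\mu$.
\end{proof}

\subsection{General matrices}

\begin{theorem}\label{ThmMax}
Assume \eqref{EqField}. Let $\mathsf S$ and $\mathsf T$ be finite sets of
vectors and $\vartheta$ a vector, all in one open orthant, such that
$\alpha<\vartheta<\beta$ for $\alpha\in\mathsf S$ and $\beta\in\mathsf T$.
There is a number $n_0$, independent of $\mu$, with the following property.

Let $\mu$ be large. Let $a^1,\ldots,a^N$ each be $\sim\mu\alpha$ for some
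$\alpha\in\mathsf S$, and let $b^1,\ldots,b^{N'}$ each be $\sim\mu\beta$ for
some $\beta\in\mathsf T$. If $N\ge n_0$ and
$\sum_sh_{a^s}=\sum_th_{b^t}$, then a general matrix with entries in the
spaces $\cH_{b^t-a^s}$ induces an isomorphism
\[ \bigoplus_sH_{a^s}\longrightarrow\bigoplus_tH_{b^t}. \]
\end{theorem}

\begin{proof}
Let $h$ be the common dimension and $\cL$ the space of induced maps. Choose
$e\sim\mu\vartheta$. For a vector $v=(v_s)$ in the source and a functional
$\lambda=(\lambda_t)$ on the target, put
\[ W(v)=\sum_sV_{e-a^s}\,v_s\subseteq H_e,\qquad
   W'(\lambda)=\sum_t\lambda_t\,V_{b^t-e}\subseteq H_e^*. \]
For $0\le w\le h_e/2$, let $\Sigma_w$ be the set of nonzero $v$ with
$\dim W(v)=w$, and $\Sigma'_w$ the set of nonzero $\lambda$ with
$\dim W'(\lambda)=w$. We check the conditions of Lemma \ref{LemIso}.

The entries of the matrix can be chosen independently. So if
$\lambda(\cL v)=0$, then $W(v)$ and $W'(\lambda)$ are orthogonal, and one of
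them has dimension at most $h_e/2$. This is condition b.

Let $v\in\Sigma_w$ and put $\theta=w/h_e$. The space $\cL v$ contains the
direct sum of the spaces $\cH_{b^t-e}W(v)$. Proposition \ref{ProGrow} gives
a constant $\gamma>0$ with
\[ \dim\cL v\ge(1+\gamma)\,\theta h. \]
On the other hand, Lemma \ref{LemRobust} with \eqref{EqSize} and
\eqref{EqEmbed} shows that the maps $V_{e-a^s}\times H_{a^s}\to H_e$ satisfy
the hypothesis of Lemma \ref{LemCount}. Here $p_s=(1+o(1))h_{a^s}/h_e$, and
$q$ is a constant independent of $\mu$ and $N$. Thus
\[ \dim\Sigma_w\le\theta\big((1+o(1))h+qh_e\big). \]
By \eqref{EqSize} the ratios $h_{a^s}/h_e$ are bounded below by a positive
constant. So we can choose $n_0$ such that $N\ge n_0$ implies
$qh_e\le\gamma h/2$. Then $\dim\Sigma_w\le\dim\cL v$ for large $\mu$.

Serre duality identifies $H_b^*$ with the cohomology of $F^\vee(-b-2)$,
compatibly with the action of $\cA$. It interchanges source and target. The
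same estimates for $F^\vee$ therefore give
$\dim\Sigma'_w\le\dim\lambda\cL$ for $\lambda\in\Sigma'_w$, after increasing
$n_0$. This is condition a.
\end{proof}

\section{Ulrich bundles of bounded rank}\label{SecUlrich}

Let $X$ and $H$ be as in Theorem \ref{ThmUl}. We construct the Ulrich bundle
from a cokernel of a map between sums of line bundles on a finite cover of
$X$. The Ulrich condition concerns only the total degree, while the line
bundles are indexed by $\ZZ^n$.

\subsection{A finite cover}
Fix $k_0$ such that $H^{k_0}$ is very ample. Let $\rho:P\to\PP^n$ be the
quotient by the symmetric group. It is finite and flat of degree $n!$, and
$\rho^*\cO(1)=\cO(1)$.

\begin{lemma}\label{LemCover}
There is a finite map $\pi:X\to\PP^n$ with $\pi^*\cO(1)=H^{k_0}$ such that
$\kk(X)\otimes_{\kk(\PP^n)}K$ is a field.
\end{lemma}

\begin{proof}
Start with any finite linear projection; for $n=1$ there is nothing more to
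prove. Let $L_0$ be the largest separable subextension of
$\kk(X)/\kk(\PP^n)$, and $L_1$ its Galois closure. After composing $\pi$
with an automorphism of $\PP^n$, we may assume that $L_1$ is unramified
along the discriminant hypersurface $\Delta$ of $\rho$.

Each transposition fixes pointwise a divisor of $P$ lying over $\Delta$, so
it lies in an inertia group over $\Delta$. Hence all transpositions act
trivially on $L_1\cap K$, which is therefore $\kk(\PP^n)$. It follows that
$L_0\otimes K$ is a field, separable over $L_0$. It remains a field after
the purely inseparable extension $\kk(X)/L_0$.
\end{proof}

Put $X'=X\times_{\PP^n}P$, with projections $g:X'\to X$ and $f:X'\to P$.
The map $g$ is finite and flat of degree $n!$, and $X'$ is a variety by the
lemma. Write $M(a)=f^*\cO(a)$. Since $X$ is Cohen--Macaulay, the sheaves
\[ F_i=f_*g^*H^i=\rho^*\pi_*H^i,\qquad 0\le i<k_0, \]
are vector bundles, of rank $\ell=\deg\pi$. Each of them satisfies
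\eqref{EqField} for the algebra $\cA=F_0$, and
$\cH_{b-a}=\Hom(M(a),M(b))$.

\subsection{The numerical conditions}
For $\beta\in\RR^n$ put $p_\beta(z)=\prod_i(z+\beta_i)$. Then $p_{a+1}(z)$
is the Euler characteristic of $\cO(a+z)$. In the Grothendieck group of
$\PP^n$ write $[\pi_*\cO_X]=\sum_ic_i[\cO(-i)]$, so that $\sum c_i=\ell$.
Define
\[ (\Phi p)(z)=\frac1\ell\sum_ic_i\,p(z-i). \]
This operator is unipotent on the rational polynomials of degree at most
$n$. For all integers $z$,
\begin{equation}\label{EqChi}
\chi\big(M(a)\otimes g^*H^z\big)=\ell\cdot(\Phi p_{a+1})(z/k_0).
\end{equation}
Indeed both sides are polynomials in $z$, and they agree when $k_0$ divides
$z$.

From now on $\mu=m/k_0$. Put
\[ Q_m=\Phi^{-1}\prod_{j=1}^n(z+j\mu). \]
This polynomial is monic, and its coefficients have a common denominator
independent of $m$. Its coefficient of $z^{n-k}$ differs from that of
$\prod(z+j\mu)$ by $O(\mu^{k-1})$. We want to write a fixed multiple of
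$Q_m$ as a signed sum of a fixed number of polynomials $p_{a+1}$. We first
do this in the limit.

For $0\le\epsilon\le1/4$ define vectors $\alpha,\beta^1,\ldots,\beta^n$ by
\[ \alpha_i=i-\tfrac12,\qquad \beta^t_t=t-\tfrac14,\qquad
   \beta^t_i=i-\epsilon\quad(i\ne t). \]

\begin{lemma}\label{LemLimit}
For some rational $\epsilon>0$ there are positive integers $y_0,\ldots,y_n$
with $R'=y_1+\cdots+y_n-y_0>0$ and
\[ \sum_{t=1}^ny_t\,p_{\beta^t}-y_0\,p_\alpha=R'\prod_{j=1}^n(z+j). \]
\end{lemma}

\begin{proof}
The identity says that the left side vanishes at $z=-1,\ldots,-n$. These are
$n$ linear equations in $y_0,\ldots,y_n$, solved by the signed maximal
minors of their matrix.

For $\epsilon=0$ the matrix $(p_{\beta^t}(-j))$ is diagonal, and both
$p_{\beta^j}(-j)$ and $p_\alpha(-j)$ have sign $(-1)^j$. So there is a
unique solution with $y_0=1$, and it is positive. Comparing coefficients of
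$z^{n-1}$ gives $y_1+\cdots+y_n=2n>1$. These strict inequalities persist for
small rational $\epsilon>0$, and we clear denominators.
\end{proof}

Fix this $\epsilon$. Passing from the limit to an exact identity must not
cost a growing number of summands. We use the fine grading for this,
changing the multidegrees of some summands and keeping their number.

\begin{proposition}\label{ProExact}
Given $n_0$, there are integers $N'>N\ge n_0$ with the following property.
For all large $m$ there are vectors $a\sim\mu\alpha$ and
$b^1,\ldots,b^{N'}$, each $b^s\sim\mu\beta^t$ for some $t$, such that
\[ \sum_{s=1}^{N'}p_{b^s+1}-N\,p_{a+1}=(N'-N)\,Q_m. \]
\end{proposition}

\begin{proof}
1. Multiply the $y_t$ by a common integer. We can arrange that they are
divisible by $2^n$, that $y_0\ge n_0$ and $y_1\ge n2^n$, and that
$R'Q_m\in2^n\ZZ[z]$ for all $m$. Put $N=y_0$ and $N'=y_1+\cdots+y_n$.

Let $a=\lfloor\mu\alpha\rfloor$. As a first choice of the $b^s$, take $y_t$
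copies of $\lfloor\mu\beta^t\rfloor$ for each $t$. The right side of the
required identity minus the left side is then a polynomial in $2^n\ZZ[z]$ of
degree less than $n$. By Lemma \ref{LemLimit}, its coefficient of $z^{n-k}$
is $O(\mu^{k-1})$.

Put $b=\lfloor\mu\beta^1\rfloor$ and $q_k=\prod_{i>k}(z+b_i+1)$. The
polynomial $q_k$ is monic of degree $n-k$, and its coefficient of $z^{n-j}$
is $O(\mu^{j-k})$. Working down from the top degree, we write the error as
\[ \sum_{k=1}^n2^{k-1}r_k\,q_k,\qquad r_k\in\ZZ,\quad r_k=O(\mu^{k-1}). \]

\noindent
2. Let $\eta=\lceil\mu^{1-1/(2n)}\rceil$, so $\eta=o(\mu)$. For large $\mu$
we have $|r_k|<\eta^k$. Expanding in base $\eta$, we write $r_k$ as a sum of
$k$ products $\delta_1\cdots\delta_k$ of integers with $|\delta_i|\le\eta$.

For each such product, replace $2^{k-1}$ copies of $b$ by the $2^{k-1}$
vectors
\[ b+(\sigma_1\delta_1,\ldots,\sigma_k\delta_k,0,\ldots,0),\qquad
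   \sigma_i=\pm1,\quad\sigma_1\cdots\sigma_k=1. \]
The sum of $\prod_{i\in I}\sigma_i$ over these signs is zero unless $I$ is
empty or all of $\{1,\ldots,k\}$. So the replacement adds exactly
$2^{k-1}\delta_1\cdots\delta_k\,q_k$ to the left side.

Altogether we use $\sum_kk2^{k-1}\le y_1$ copies of $b$, and the error is
removed. The new vectors are still $\sim\mu\beta^1$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{ThmUl}]
Put $\vartheta_i=i-3/8$. For $j=1,\ldots,n$, the vectors
\[ \alpha-j\ <\ \vartheta-j\ <\ \beta^t-j \]
lie in the open orthant where exactly the first $j$ coordinates are
negative. Let $n_0$ be the largest of the numbers given by Theorem
\ref{ThmMax} for these $n$ configurations and the bundles
$F_0,\ldots,F_{k_0-1}$. Apply Proposition \ref{ProExact}, and for large $m$
put
\[ A=M(a)^{N},\qquad B=\bigoplus_{s=1}^{N'}M(b^s). \]
The polynomial $\Phi Q_m$ vanishes at $-j\mu$. So by \eqref{EqChi}, the
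bundles $A\otimes g^*H^{-jm}$ and $B\otimes g^*H^{-jm}$ have the same Euler
characteristic.

Write $-jm=k_0z+i$ with $0\le i<k_0$. The direct image on $P$ of
$M(a)\otimes g^*H^{-jm}$ is $F_i(a+z)$, where $a+z\sim\mu(\alpha-j)$, and
similarly for the $b^s$. By Lemma \ref{LemVanish}, both
$A\otimes g^*H^{-jm}$ and $B\otimes g^*H^{-jm}$ have cohomology only in
degree $j$. These two cohomology spaces therefore have the same dimension.
By Theorem \ref{ThmMax}, a general $\phi\in\Hom(A,B)$ induces an isomorphism
between them.

A general $\phi$ does so for all $j=1,\ldots,n$ at once. It is also an
injective map of sheaves, since $X'$ is a variety, $N'>N$, and every
$\Hom(M(a),M(b^s))$ is nonzero. Define $E$ by the exact sequence
\[ 0\longrightarrow g_*A\xrightarrow{\ g_*\phi\ }g_*B\longrightarrow E
   \longrightarrow0. \]
Then $E\otimes H^{-jm}$ has no cohomology for $j=1,\ldots,n$. The rank of
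$E$ is $R=n!\,(N'-N)$, which is positive and independent of $m$. So $E$ is
an Ulrich sheaf for $H^m$.

Finally, $E$ is maximal Cohen--Macaulay and has a finite resolution by
vector bundles. By the Auslander--Buchsbaum formula it is a vector bundle.
\end{proof}

\end{document}
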